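\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{ex}[teo]{Example}
\numberwithin{equation}{section}

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\nn}{\mathbb{N}}
\newcommand{\eps}{\epsilon}
\newcommand{\rH}{\overline{H}{}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calX}{\mathcal{X}}

\title{Vanishing of reduced $\ell^p$-cohomology at almost every exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gromov conjectured that the reduced $\ell^p$-cohomology of an infinite amenable group vanishes in every degree when $1<p<\infty$. For $p=2$ this is proved with von Neumann dimension, which has no adequate analogue for general $p$. We vary the exponent instead. For any countable group and all $p$ outside a countable set, we show that every non-zero class survives in $\ell^{p_1}$-cohomology for some $p_1>p$. We then prove the conjecture, in all degrees and for all but countably many $p$, for infinite elementary amenable groups without infinite torsion subgroups, for finitely generated branch groups, and for topological full groups of minimal Cantor systems. This includes all torsion-free solvable groups, Grigorchuk's group and the simple amenable groups of Juschenko and Monod.
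\end{abstract}

\section{Introduction}

Let $\Gamma$ be a countable group and $1<p<\infty$. The reduced $\ell^p$-cohomology $\rH^k(\Gamma,\ell^p)$ is the space of $k$-cocycles with values in the regular representation on $\ell^p=\ell^p(\Gamma)$, divided by the closure of the coboundaries. When $\Gamma$ acts freely and cocompactly on a $k$-connected simplicial complex, it can be computed with the $p$-summable cochains of that complex. Gromov raised the following question in \cite[\S8.A]{Gro}, and a positive answer is commonly referred to as his conjecture: if $\Gamma$ is infinite and amenable, is $\rH^k(\Gamma,\ell^p)=0$ for all $k$ and all $p$?

Cheeger and Gromov \cite{CG} settled the case $p=2$ by showing that these spaces have von Neumann dimension zero. It is thus natural to look for a dimension of invariant subspaces of $\ell^p$. Gournay \cite{Gou1} constructed one for amenable groups by dynamical means (see also \cite{Gou2,Hay}). However, Monod and Petersen \cite{MP} showed that for $p>2$, and already for $\Gamma=\zz$, no dimension can have the positivity and continuity properties of the $\ell^2$ theory. Other methods have been successful in degree one, for instance for polycyclic groups \cite{Tes}, and for Liouville groups or $p\le2$ \cite{Gou3}. In higher degrees and for $p\ne2$, the published results known to us require an infinite centre or, more generally, infinitely many finite conjugacy classes \cite{Gro,Kap}. They cover the virtually nilpotent groups.

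We compare different exponents through the maps $\rH^k(\Gamma,\ell^p)\to\rH^k(\Gamma,\ell^{p_1})$, where $p<p_1$. A monotonicity argument shows that, for all but countably many $p$, a class killed by all of these maps is zero. One may therefore afford an arbitrarily small loss in the exponent. With such a loss, a product of many infinite finitely generated groups has vanishing homology in degree zero, as a non-amenable group does. Ordinary homological algebra then becomes available, although it does not apply to reduced cohomology.

Comparison of exponents is the subject of $L_{q,p}$-cohomology \cite{GT}, and Gournay \cite{Gou3} proved that the comparison maps are injective in degree one under isoperimetric assumptions. Our use of commuting elements descends from Gromov's argument for groups with infinite centre. Our use of stabilizers of finite sets follows the $\ell^2$ argument of Bader, Furman and Sauer \cite{BFS} for Thompson's groups.

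Call a faithful action of a group by homeomorphisms of a non-empty Hausdorff space \emph{strongly micro-supported} if, for every non-empty open set $U$, some infinite finitely generated subgroup fixes every point outside $U$.

\begin{teo}\label{main}
Let $\Gamma$ be an infinite countable group satisfying one of the following conditions:
\begin{enumerate}\renewcommand{\labelenumi}{{\normalfont(\alph{enumi})}}
\item $\Gamma$ is elementary amenable and has no infinite torsion subgroup;
\item $\Gamma$ is amenable and has a non-trivial torsion-free abelian normal subgroup;
\item $\Gamma$, or a normal subgroup of $\Gamma$, has a strongly micro-supported action.
\end{enumerate}
Then the map $\rH^k(\Gamma,\ell^p)\to\rH^k(\Gamma,\ell^{p_1})$ is zero for all $k\geq0$ and all $1<p<p_1<\infty$. Moreover, there is a countable set $\calE$ such that
\[
\rH^k(\Gamma,\ell^p)=0\qquad\text{for all }k\ge0\text{ and all }p\in(1,\infty)\smallsetminus\calE .
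\]
\end{teo}

No assumption on rank, derived length or finiteness properties is made. Case (a) contains every non-trivial countable torsion-free elementary amenable group. Case (c) contains many of the standard amenable groups that are not elementary: Grigorchuk's group, the Basilica group, and the finitely generated simple amenable groups of \cite{JM} (see example \ref{examples}).

The theorem falls short of the full conjecture in two respects. We do not prove that $\calE$ can be taken empty. Also, some amenable groups, such as $\zz/2\zz\wr\zz^2$, satisfy none of the three conditions.

\section{Definition and properties of almost acyclicity}

Functions are complex valued. We view $\ell^r=\ell^r(\Gamma)$ as a right $\Gamma$-module by $mg=m*\delta_g$. Young's inequality reads
\begin{equation}\label{young}
\|m*u\|_s\le\|m\|_r\|u\|_t\qquad\text{when}\qquad \tfrac1r-\tfrac1s=1-\tfrac1t .
\end{equation}
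The letter $q$ always denotes the exponent conjugate to $p$.

For a subgroup $G\le\Gamma$ and a right $G$-module $M$, the homology $H_*(G,M)$ is computed by the complex $M\otimes_G\zz[G^{k+1}]$. A $k$-chain can be written uniquely as a finite sum $z=\sum_\sigma m_\sigma\otimes\sigma$ over simplices of the form $\sigma=(e,g_1,\dots,g_k)$. The $m_\sigma$ are its \emph{coefficients}, and its \emph{support} is the set of $\sigma$ with $m_\sigma\neq0$. The boundary is
\begin{equation}\label{bord}
\partial(m\otimes\sigma)=mg_1\otimes(e,g_1^{-1}g_2,\dots,g_1^{-1}g_k)+\sum_{i=1}^k(-1)^i\,m\otimes(e,g_1,\dots,\widehat{g_i},\dots,g_k).
\end{equation}
An $\ell^r$-chain is a chain with coefficients in $\ell^r$. When it is defined, $z*u$ denotes the chain $\sum(m_\sigma*u)\otimes\sigma$.

An $\ell^p$-cochain of $\Gamma$ is an arbitrary family $c=(c_\sigma)$ of elements of $\ell^p$, and the space of cochains carries the product topology. Its dual is the space of $\ell^q$-chains, through $\langle c,z\rangle=\sum_\sigma\sum_{x\in\Gamma}c_\sigma(x)m_\sigma(x)$. The coboundary is the transpose of $\partial$. By the Hahn--Banach theorem, \emph{an $\ell^p$-cocycle has trivial reduced class if and only if it annihilates all $\ell^q$-cycles}. The first assertion of theorem \ref{main} is therefore equivalent to the following:
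\begin{equation}\tag{V}\label{V}
\text{whenever $1<r<q<\infty$, every $\ell^p$-cocycle annihilates every $\ell^r$-cycle.}
\end{equation}

\begin{defi}
A subgroup $G\le\Gamma$ is \emph{$(k,\eps)$-acyclic} if the map $H_j(G,\ell^r)\to H_j(G,\ell^s)$ is zero whenever $0\le j\le k$, $1\le r<s<\infty$ and $\frac1r-\frac1s\ge\eps$. It is \emph{almost acyclic} if it is $(k,\eps)$-acyclic for all $k\geq 0$ and all $\eps>0$.
\end{defi}

The coefficients are always functions on the ambient group $\Gamma$. If $\Gamma$ itself is almost acyclic, then for $r<q$ every $\ell^r$-cycle is the boundary of an $\ell^q$-chain, so \eqref{V} holds.

We shall establish the following properties, in which $G$ is a subgroup of $\Gamma$.
\begin{enumerate}\renewcommand{\labelenumi}{{\normalfont P\arabic{enumi}}}
\item (Continuity) There is a countable set $\calE$, depending only on $\Gamma$, such that for $p\notin\calE$ every non-zero class of $\rH^k(\Gamma,\ell^p)$ has non-zero image in $\rH^k(\Gamma,\ell^{p_1})$ for some $p_1>p$.
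\item (Locality) If every finite subset of $G$ lies in a $(k,\eps)$-acyclic subgroup of $G$, then $G$ is $(k,\eps)$-acyclic.
\item (Centralizers) Suppose that every finitely generated subgroup of $G$ is centralized by a subgroup of $G$ which is a direct product of $n$ infinite finitely generated groups. Then $G$ is $(k,2/n)$-acyclic for all $k$.
\item (Normal subgroups) If $G$ has a $(k,\eps)$-acyclic normal subgroup, then $G$ is $(k,(k+1)\eps)$-acyclic. In particular, a group with an almost acyclic normal subgroup is almost acyclic.
\item (Stabilizers) If $G$ acts on a non-empty set and the pointwise stabilizer of every non-empty finite subset is almost acyclic, then $G$ is almost acyclic.
\item (Finite rank) If $\Gamma$ is amenable and has a non-trivial torsion-free abelian normal subgroup of finite rank, then \eqref{V} holds.
\item (Small supports) If $G$ has a strongly micro-supported action, then $G$ is almost acyclic.
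\item (Alternative) If $\Gamma$ is infinite, elementary amenable and has no infinite torsion subgroup, then either $\Gamma$ is almost acyclic or it has a non-trivial torsion-free abelian normal subgroup of finite rank.
\end{enumerate}

\begin{proof}[Proof of theorem \ref{main}]
By P1, it suffices to prove \eqref{V}. In case (a), use P8 and P6. In case (b), use P6 if the normal subgroup has finite rank. Otherwise it contains $\zz^n$ for every $n$, so $\Gamma$ is almost acyclic by P3 and P4. In case (c), use P7 and P4.
\end{proof}

Properties P2--P5 are proved in section \ref{s3}, and P7 and P8 are deduced from them in section \ref{s4}. Section \ref{s5} contains the proof of P1. Property P6 needs Fourier analysis over a number field and is treated in appendix \ref{app}.

\section{Proof of properties P2--P5}\label{s3}

\subsection{Flows to infinity}

The loss of exponent comes from a single estimate. The flow used to prove it is the one of Levin and Peres \cite{LP}.

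\begin{lem}\label{flow}
Let $H=H_1\times\dots\times H_n$ be a product of $n\geq2$ infinite finitely generated groups. There are a finite set $S\subset H$ and functions $\theta_h$ on $H$, for $h\in S$, such that
\[
\delta_e=\sum_{h\in S}\theta_h*(\delta_e-\delta_h),
\]
and $\theta_h\in\ell^t(H)$ whenever $1-\frac1t>\frac1n$.
\end{lem}

\begin{proof}
Choose a finite symmetric generating set $S_i$ of $H_i$, and a geodesic ray $\gamma_i:\nn\to H_i$ starting at $e$ with $\gamma_i(j)^{-1}\gamma_i(j+1)\in S_i$. The map $\gamma(a)=\gamma_1(a_1)\cdots\gamma_n(a_n)$ from $\nn^n$ to $H$ is injective. Put $S=\bigcup S_i$ and $|a|=\sum a_i$.

Consider the Markov chain on $\nn^n$ which starts at $0$ and, from $a$, increases the $i$-th coordinate by one with probability $(a_i+1)/(|a|+n)$. At time $j$ it is uniformly distributed on the $N_j=\binom{j+n-1}{n-1}$ points with $|a|=j$. Indeed, by induction, a point $b$ with $|b|=j+1$ is reached with probability
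\[
\sum_i\frac1{N_j}\,\frac{b_i}{j+n}=\frac{j+1}{N_j(j+n)}=\frac1{N_{j+1}} .
\]
Let $\theta_h(g)$ be the probability that the image of the chain under $\gamma$ makes a step from $g$ to $gh$. Then $\sum_h\theta_h(g)$ is the probability of leaving $g$, and $\sum_h\theta_h(gh^{-1})$ is the probability of entering $g$. Their difference is $\delta_e(g)$, which is the required identity.

Finally $\theta_h$ vanishes outside the image of $\gamma$, and $\theta_h(\gamma(a))\le1/N_{|a|}$. Thus $\|\theta_h\|_t^t\le\sum_jN_j^{1-t}$. This is finite when $(n-1)(t-1)>1$, that is, when $1-\frac1t>\frac1n$.
\end{proof}

\subsection{Homological properties}

Property P2 holds because a chain involves only finitely many elements of $G$.

We shall use the following standard fact. Let $w$ be a cycle of a subgroup $L\le G$ with coefficients in a $G$-module, and let $h\in G$ centralize $L$. Then
\begin{equation}\label{inner}
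w*\delta_h-w\quad\text{is a boundary in }G .
\end{equation}
Indeed, $mh\otimes(g_0,\dots,g_k)=m\otimes(g_0h,\dots,g_kh)$ when the $g_i$ lie in $L$. Right multiplication of all vertices by $h$ is equivariantly chain homotopic to the identity.

\begin{proof}[Proof of P3]
Let $\frac1r-\frac1s\ge\frac2n$, which forces $n\geq 2$. Define $t$ by $1-\frac1t=\frac1r-\frac1s$. An $\ell^r$-cycle $z$ of $G$ is a cycle of some finitely generated subgroup $L$. Apply lemma \ref{flow} to a product $H\le G$ centralizing $L$.

By \eqref{young}, right convolution by $\theta_h$ maps $\ell^r$ to $\ell^s$, and it commutes with the action of $L$. Hence $w_h=z*\theta_h$ is an $\ell^s$-cycle of $L$. By \eqref{inner},
\[
z=\sum_{h\in S}(w_h-w_h*\delta_h)
\]
is the boundary of an $\ell^s$-chain of $G$.
\end{proof}

\begin{proof}[Proof of P4]
Let $N$ be the normal subgroup, and suppose that $\frac1r-\frac1s\ge(k+1)\eps$. Choose exponents $r=r_0<r_1<\dots<r_{k+1}=s$ with $\frac1{r_i}-\frac1{r_{i+1}}\ge\eps$. The Hochschild--Serre spectral sequence \cite[VII.6]{Br}
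\[
E^2_{a,b}=H_a\big(G/N,H_b(N,\ell^{r_i})\big)\ \Longrightarrow\ H_{a+b}(G,\ell^{r_i})
\]
is natural in the module. For $b\le k$, the inclusion $\ell^{r_i}\subset\ell^{r_{i+1}}$ induces the zero map on $E^2_{a,b}$, hence on $E^\infty_{a,b}$. For $j\le k$, it therefore lowers by one step the associated filtration $0=F_{-1}\subset F_0\subset\dots\subset F_j=H_j$. A composition of $k+1$ such maps is zero.
\end{proof}

\begin{proof}[Proof of P5]
For $1<s<\infty$ put $\ell^{s-}=\bigcup_{r<s}\ell^r$. A subgroup $L$ is almost acyclic if and only if $H_*(L,\ell^{s-})=0$ for all $s$. Indeed, the map from $H_*(L,\ell^r)$ to $H_*(L,\ell^s)$ factors through $H_*(L,\ell^{s-})$ when $r<s$. Conversely, a cycle with coefficients in $\ell^{s-}$ is an $\ell^r$-cycle for some $r<s$, and if $L$ is almost acyclic it bounds in $\ell^{(r+s)/2}$.

Let $X$ be the set on which $G$ acts. The permutation modules $\zz[X^{a+1}]$ form a resolution of $\zz$. This gives a spectral sequence \cite[VII.5 and VII.7]{Br}
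\[
E^1_{a,b}=\bigoplus_{x\in G\backslash X^{a+1}}H_b(G_x,\ell^{s-})\ \Longrightarrow\ H_{a+b}(G,\ell^{s-}),
\]
where $G_x$ is the stabilizer of the tuple $x$. All its terms vanish by hypothesis.
\end{proof}

\section{Further properties in special cases}\label{s4}

We begin with micro-supported groups.

\begin{proof}[Proof of P7]
Let $G$ act on $X$. Non-empty open subsets of $X$ are infinite, since they support infinite groups of permutations. Fix a non-empty finite set $P\subset X$, and let $G_P$ be its pointwise stabilizer. Let $G_P^0$ be the normal subgroup of $G_P$ formed by the elements which are the identity near $P$.

A finitely generated subgroup $L\le G_P^0$ is the identity on some open set $U\supset P$. Given $n$, choose pairwise disjoint non-empty open sets $U_1,\dots,U_n\subset U$, all disjoint from a neighbourhood of $P$. Let $H_i$ be an infinite finitely generated subgroup fixing every point outside $U_i$. The $H_i$ lie in $G_P^0$, generate their direct product, and centralize $L$. By P3, the group $G_P^0$ is almost acyclic. So is $G_P$ by P4, and so is $G$ by P5.
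\end{proof}

\begin{ex}\label{examples}
The following actions are strongly micro-supported.

\emph{Finitely generated branch groups}, such as Grigorchuk's group, acting on the boundary of their rooted tree. The rigid stabilizer of a level has finite index, and is the direct product of the pairwise conjugate rigid stabilizers of the vertices of that level. The latter are therefore infinite and finitely generated.

\emph{Torsion-free weakly branch groups}, since their rigid stabilizers contain $\zz$. The Basilica group is of this kind \cite{GZ}, and it is amenable \cite{BV}.

\emph{The topological full group of a minimal homeomorphism of the Cantor set, and its commutator subgroup.} Any non-empty open set contains disjoint non-empty clopen sets $U$ and $U'$ which are exchanged by an involution of the full group supported on $U\cup U'$. The first return map to $U$, extended by the identity, has infinite order. So has its commutator with the involution. These groups are amenable, and for minimal subshifts the commutator subgroup is finitely generated and simple (see \cite{JM}).
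\end{ex}

We turn to elementary amenable groups, and refer to \cite{Rob} for standard facts on nilpotent and solvable groups. The Hirsch length $h(F)$ of a locally nilpotent group $F$ is the supremum of the Hirsch lengths of its finitely generated subgroups. We write $R(G)$ for the Hirsch--Plotkin radical of $G$, its largest locally nilpotent normal subgroup.

\begin{lem}\label{nil}
If $h(R(G))\ge n(n+1)/2$, then $G$ is $\big(k,2(k+1)^2/n\big)$-acyclic for all $k$.
\end{lem}

\begin{proof}
Every finite subset of $R(G)$ lies in a finitely generated nilpotent subgroup $N\le R(G)$ with $h(N)\ge n(n+1)/2$. Let $A$ be a maximal abelian normal subgroup of $N$, and let $a$ be its rank. Since $A$ is its own centralizer in $N$, the group $N/A$ acts on $A\otimes\qq$ with finite kernel. This action is unipotent, so $h(N)\le a+a(a-1)/2$ and $a\ge n$.

By P3, the group $A$ is $(k,2/n)$-acyclic. Now apply P4 to pass to $N$, then P2 to pass to $R(G)$, and P4 again to pass to $G$.
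\end{proof}

\begin{lem}\label{struct}
Let $G$ be virtually solvable with no infinite torsion subgroup, and suppose that $h(R(G))\le d<\infty$.
\begin{enumerate}\renewcommand{\labelenumi}{{\normalfont\alph{enumi}.}}
\item There is a homomorphism $G\to\GL_d(\qq)$ whose kernel has finite commutator subgroup.
\item If $G$ is infinite, it has a non-trivial torsion-free abelian normal subgroup of finite rank.
\end{enumerate}
\end{lem}

\begin{proof}
The union $T$ of the finite normal subgroups of $G$ is a torsion subgroup, hence is finite. The group $\bar G=G/T$ has no infinite torsion subgroup and no non-trivial finite normal subgroup. Consequently $F=R(\bar G)$ is torsion-free.

The centralizer of $T$ in the preimage of $F$ has finite index in that preimage and is normal in $G$. It is locally nilpotent, being a central extension of a subgroup of $F$. Hence $h(F)\le d$, and $F$ is nilpotent.

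a. The group $\bar G$ acts on the rational Mal'cev Lie algebra of $F$, which has dimension at most $d$. The kernel is the centralizer $C$ of $F$ in $\bar G$. It suffices to show that $C$ is abelian.

Let $C_0$ be the largest solvable normal subgroup of $C$, which has finite index in $C$. The Fitting subgroup of $C_0$ lies in $F$, so it is central in $C_0$. In a solvable group the Fitting subgroup contains its centralizer. Thus $C_0\le F$, and $C_0$ is central in $C$. By Schur's theorem $[C,C]$ is finite. It is normal in $\bar G$, hence trivial.

b. The group $\bar G$ is infinite and virtually solvable, so $F\neq1$. The centre $Z$ of $F$ is then non-trivial, torsion-free and of finite rank. Let $Z_0$ be the centralizer of $T$ in the preimage of $Z$. It is normal in $G$, and its commutators lie in its central subgroup $T\cap Z_0$. Hence $x\mapsto x^{2|T|}$ is an endomorphism of $Z_0$ with kernel $T\cap Z_0$. Its image is normal in $G$ and isomorphic to a subgroup of finite index of $Z$.
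\end{proof}

Two classical results are needed. The first is the Tits alternative \cite[Theorem 1]{Ti}: a linear group in characteristic zero, finitely generated or not, is virtually solvable or contains a non-abelian free group.

The second is the hierarchy of \cite[\S3]{KLM}. Let $\calX_0$ be the class of trivial groups. Let $\calX_{\alpha+1}$ consist of the groups having a normal subgroup which is locally in $\calX_\alpha$, with finitely generated virtually abelian quotient. Take unions at limit ordinals. Each $\calX_\alpha$ is closed under passing to subgroups, and every elementary amenable group belongs to one of them.

\begin{prop}\label{alt}
Let $G\le\Gamma$ be elementary amenable with no infinite torsion subgroup. Then $G$ is almost acyclic or virtually solvable.
\end{prop}

\begin{proof}
We use transfinite induction, in which only the successor step needs an argument. Let $G\in\calX_{\alpha+1}$, and assume that $G$ is not almost acyclic. There is a normal subgroup $N$, with $G/N$ virtually abelian, which is the union of an increasing sequence of finitely generated groups $N_i\in\calX_\alpha$.

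By P4, there are $k$ and $\eps$ such that $N$ is not $(k,\eps)$-acyclic. By P2, after discarding finitely many terms, no $N_i$ is $(k,\eps)$-acyclic. The $N_i$ are then virtually solvable by the induction hypothesis. By lemma \ref{nil}, the numbers $h(R(N_i))$ have a common finite bound $d$. Lemma \ref{struct}.a gives homomorphisms $\rho_i:N_i\to\GL_d(\qq)$ whose kernels have finite commutator subgroups.

A non-principal ultraproduct of the $\rho_i$ is a homomorphism $\rho:N\to\GL_d({}^*\qq)$, where the ultrapower ${}^*\qq$ is a field of characteristic zero. The image of $\rho$ is amenable, hence virtually solvable by the Tits alternative. Every finitely generated subgroup of $\ker\rho$ lies in some $\ker\rho_i$. So the commutator subgroup of $\ker\rho$ is locally finite, and therefore finite.

Extensions of virtually solvable groups by virtually solvable groups are virtually solvable. This applies successively to $\ker\rho$, to $N$ and to $G$.
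\end{proof}

\begin{proof}[Proof of P8]
If $\Gamma$ is not almost acyclic, it is virtually solvable by proposition \ref{alt}, and $h(R(\Gamma))$ is finite by lemma \ref{nil}. Apply lemma \ref{struct}.b.
\end{proof}

\section{P1 and monotonicity in the exponent}\label{s5}

In general, an $\ell^q$ solution of a convolution equation has no reason to be a limit of solutions with better summability. The next theorem says that this can fail for only countably many $q$.

\begin{teo}\label{cont}
Let $I$ be a countable set and let $Z$ be a linear space of functions on $I$. Put $Z_r=Z\cap\ell^r(I)$. For all but countably many $q\in(1,\infty)$, the union $\bigcup_{1<r<q}Z_r$ is dense in $Z_q$ for the $\ell^q$ norm.
\end{teo}

\begin{proof}
For a finitely supported function $x:I\to\qq+i\qq$, set
\[
f_x(r)=\inf\{\|x-z\|_r: z\in Z_r\},\qquad 1<r<\infty .
\]
As $r$ increases, the space $Z_r$ grows and the norm decreases. So $f_x$ is non-increasing and has only countably many discontinuities. There are countably many $x$. Hence, for all but countably many $q$, every $f_x$ is continuous at $q$.

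Fix such a $q$, and let $Y$ be the closure of $\bigcup_{1<r<q}Z_r$ in $\ell^q(I)$. Write $\dist_q$ for the distance in $\ell^q(I)$. For every $x$ as above,
\[
\dist_q(x,Y)\le\inf_{1<r<q}f_x(r)=f_x(q)=\dist_q(x,Z_q).
\]
These $x$ are dense in $\ell^q(I)$, and both distances are continuous in $x$. The inequality $\dist_q(x,Y)\le\dist_q(x,Z_q)$ thus holds for all $x\in\ell^q(I)$. Taking $x\in Z_q$ gives $Z_q\subset Y$.
\end{proof}

\begin{proof}[Proof of P1]
For each $k$ and each finite set $\Sigma$ of $k$-simplices, apply theorem \ref{cont} with $I=\Gamma\times\Sigma$, taking for $Z$ the space of cycles supported on $\Sigma$. There are countably many pairs $(k,\Sigma)$. Let $\calE$ be the countable set of those $p$ whose conjugate $q$ is exceptional for at least one pair.

Let $p\notin\calE$, and let $c$ be an $\ell^p$-cocycle with non-zero reduced class. It pairs non-trivially with some $\ell^q$-cycle, whose support is a finite set $\Sigma$. The pairing with $c$ is continuous on $\ell^q(\Gamma\times\Sigma)$. So $c$ also pairs non-trivially with an $\ell^r$-cycle, for some $1<r<q$. The class of $c$ in $\rH^k(\Gamma,\ell^{p_1})$ is then non-zero, where $p_1>p$ is the conjugate of $r$.
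\end{proof}

\begin{cor}
For every countable group $\Gamma$ and every $k$, the set of $p\in(1,\infty)$ with $\rH^k(\Gamma,\ell^p)\neq0$ is the union of an open set and a countable set.
\end{cor}

\begin{proof}
If $p\notin\calE$ belongs to this set, then by P1 so does an interval $[p,p_1]$ with $p_1>p$. Thus $p$ is an interior point, or the left endpoint of a component of the interior.
\end{proof}

\appendix
\section{Normal subgroups of finite rank and P6}\label{app}

Let $\Gamma$ be amenable, with a non-trivial torsion-free abelian normal subgroup $A$ of finite rank. Fix $1<r<q$, an $\ell^p$-cocycle $c$ and an $\ell^r$-cycle $z$, both of degree $k$. We must show that $\langle c,z\rangle=0$. The plan is to approximate $z$ by cycles whose coefficients have no spectrum near the trivial character of a suitable subgroup of $A$. Such cycles are boundaries.

\begin{lem}\label{reduc}
After changing $z$ by the boundary of an $\ell^r$-chain, we may assume that $z$ is a cycle of a subgroup $G\le\Gamma$ with the following property. There is a normal subgroup $B$ of $G$, identified with the additive group of the ring $\calO_S$ of $S$-integers of a number field $K$, such that each $g\in G$ acts on $B$ by $g^{-1}bg=\lambda_gb$ for some $\lambda_g\in\calO_S^\times$. Here $S$ is a finite set of places containing the archimedean ones.
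\end{lem}

\begin{proof}
The chain $z$ is a cycle of a finitely generated subgroup $G_1$. The image of $G_1$ in $\GL(A\otimes\qq)$ is virtually solvable by the Tits alternative. By the Lie--Kolchin--Mal'cev theorem, a subgroup $G_0$ of finite index in $G_1$ is triangularizable over $\overline\qq$. The transfer shows that $H_k(G_0,\ell^r)\to H_k(G_1,\ell^r)$ is onto \cite[III.9]{Br}. So we may assume that $z$ is a cycle of $G_0$.

The space of vectors of $A\otimes\qq$ fixed by $[G_0,G_0]$ is non-zero and $G_0$-invariant. Let $W$ be a minimal non-zero invariant subspace of it, and let $\Lambda$ be the image of $G_0$ in $\GL(W)$. The $\qq$-algebra $K$ generated by $\Lambda$ is commutative and acts faithfully and irreducibly on $W$. Hence $K$ is a number field, and $W=Ka$ for some non-zero $a\in A$.

The group $\Lambda\le K^\times$ is finitely generated. Let $S$ consist of the archimedean places and of the finitely many places where some element of $\Lambda$ is not a unit. Then $\calO_K[\Lambda]=\calO_S$, where $\calO_K$ is the ring of integers. Since $\zz[\Lambda]$ spans $K$ over $\qq$, there is an integer $l\geq1$ with $l\calO_K\subset\zz[\Lambda]$. It follows that $l\calO_S\subset\zz[\Lambda]$. Take $B=l\calO_Sa\subset A$ and $G=BG_0$.
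\end{proof}

We recall some standard facts (see \cite{We}). Put $K_S=\prod_{v\in S}K_v$ and $N(x)=\prod_{v\in S}|x_v|_v$, with normalized absolute values. Multiplication by $\tau\in K_S^\times$ scales Haar measure by $N(\tau)$. The product formula gives $N(\lambda_g)=1$.

The group $B$ is discrete and cocompact in $K_S$. A pairing $(x,\xi)\mapsto\chi(x\xi)$ identifies $K_S$ with its dual, and the dual of $B$ with $X=K_S/B^\perp$, where $B^\perp$ is also discrete and cocompact. We normalize Haar measure so that $X$ has volume one. For $u\in\ell^2(B)$ let $\hat u(\xi)=\sum_bu(b)\chi(b\xi)$, an element of $L^2(X)$. The conjugate $u^g=\delta_{g^{-1}}*u*\delta_g$ has transform $\hat u(\lambda_g\xi)$.

\begin{lem}\label{mult}
Let $F\subset G$ be finite. There are an open neighbourhood $V$ of $0$ in $X$ and functions $u_n$ on $B$ such that:
\begin{enumerate}\renewcommand{\labelenumi}{{\normalfont\alph{enumi}.}}
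\item for every $t>1$, $u_n\in\ell^t(B)$ and $\|u_n\|_t\to0$;
\item $\hat u_n=1$ almost everywhere on some open neighbourhood $V_n$ of $0$;
\item $\widehat{u_n^g}=\hat u_n$ almost everywhere on $V$, for all $n$ and all $g\in F$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Omega\subset K_S$ be a product of closed balls centred at $0$, so small that $\Omega-\Omega$ meets $B$ and $B^\perp$ only in $0$. Let $\psi$ be a Schwartz--Bruhat function with compact support in $\Omega\cap K_S^\times$, such that $\int\psi\,d^\times\tau=1$ for a Haar measure $d^\times\tau$ of $K_S^\times$. Define
\[
D_n=\{\tau\in K_S^\times: |\tau_v|_v\le1\text{ for all }v,\ N(\tau)\le1/n\},\qquad
\Phi_n(\xi)=\int_{D_n}\psi(\xi/\tau)\,d^\times\tau .
\]
We have $\tau\Omega\subset\Omega$ for $\tau\in D_1$. Thus $\Phi_n$ is a bounded function vanishing outside $\Omega$, and we regard it as a function on $X$. Let $u_n$ be determined by $\hat u_n=\Phi_n$.

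For every $\alpha>0$,
\begin{equation}\label{integ}
\int_{D_1}N(\tau)^\alpha\,d^\times\tau=\prod_{v\in S}\int_{|\tau_v|_v\le1}|\tau_v|_v^\alpha\,d^\times\tau_v<\infty .
\end{equation}
Fubini's theorem therefore gives
\[
u_n(b)=\int_{D_n}N(\tau)\,\check\psi(\tau b)\,d^\times\tau,\qquad\text{where }\ \check\psi(x)=\int_{K_S}\psi(\xi)\overline{\chi(x\xi)}\,d\xi .
\]
The function $\Psi(x)=\sup_{y\in\Omega}|\check\psi(x+y)|$ belongs to $L^t(K_S)$, because $\check\psi$ is a Schwartz--Bruhat function. For $\tau\in D_1$ and $y\in\Omega$ we have $|\check\psi(\tau b)|\le\Psi(\tau(b+y))$. The sets $b+\Omega$ are disjoint, so
\[
\mathrm{vol}(\Omega)\sum_{b\in B}|\check\psi(\tau b)|^t\le\int_{K_S}\Psi(\tau x)^t\,dx=N(\tau)^{-1}\|\Psi\|_t^t .
\]
By Minkowski's inequality,
\[
\|u_n\|_t\le C_t\int_{D_n}N(\tau)^{1-1/t}\,d^\times\tau .
\]
This is finite and tends to $0$, by \eqref{integ} and because $\bigcap D_n=\varnothing$. This proves a.

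Let $\kappa>0$ be the minimum of $|\eta_v|_v$ over $v\in S$ and $\eta$ in the support of $\psi$. Let $\Omega_0\subset\Omega$ be the set where $|\xi_v|_v<\kappa$ for all $v$. For $\xi\in\Omega_0\cap K_S^\times$, the conditions $|\tau_v|_v\le1$ hold automatically when $\psi(\xi/\tau)\ne0$. Substituting $\eta=\xi/\tau$ yields
\[
\Phi_n(\xi)=\int_{N(\eta)\ge nN(\xi)}\psi(\eta)\,d^\times\eta .
\]
This equals $1$ when $nN(\xi)<\kappa^{|S|}$, which proves b, since $K_S\smallsetminus K_S^\times$ has measure zero. It depends only on $N(\xi)$, and $N(\lambda_g)=1$. So c holds with $V$ the image of $\Omega_0\cap\bigcap_{g\in F}\lambda_g^{-1}\Omega_0$.
\end{proof}

For an open neighbourhood $U$ of $0$ in $X$, let
\[
M_U=\{m\in\ell^q(\Gamma): m*\phi=0\text{ for all }\phi\in\ell^1(B)\text{ such that }\hat\phi\text{ vanishes outside }U\}.
\]
This is a closed $\ell^1(B)$-submodule of $\ell^q$, and it grows when $U$ shrinks. Since $M_Ug\subset M_{\lambda_g^{-1}U}$, the directed union $M=\bigcup_UM_U$ is a $G$-module.

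\begin{lem}\label{away}
$H_*(G,M)=0$.
\end{lem}

\begin{proof}
By the Hochschild--Serre spectral sequence, and since homology commutes with directed unions, it suffices to show that $H_*(B,M_U)=0$.

Choose $\phi\in\ell^1(B)$ such that $\hat\phi$ is non-negative, positive at $0$, and zero outside $U$. By compactness of $X$, there are $b_1,\dots,b_l\in B$ such that
\[
\omega=\phi+\sum_{i=1}^l(\delta_e-\delta_{b_i^{-1}})*(\delta_e-\delta_{b_i})
\]
has a strictly positive transform. By Wiener's lemma, $\omega$ is invertible in $\ell^1(B)$. As $B$ is abelian, $\omega$ induces an automorphism of $H_*(B,M_U)$. But $\phi$ acts as zero on $M_U$, and the other terms act as zero on homology by \eqref{inner}. So this automorphism is the zero map.
\end{proof}

\begin{lem}\label{baire}
Let $y_n$ be cycles of $G$ of a fixed degree, with supports in a fixed finite set and coefficients in a fixed $M_V$. Suppose that $\|y_n\|_q\to0$. Then $y_n=\partial w_n$ for chains $w_n$ with supports in a fixed finite set, coefficients in $M$, and $\|w_n\|_q\to0$.
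\end{lem}

\begin{proof}
Let $Y$ be the Banach space of all cycles with support in the given finite set and coefficients in $M_V$. Let $\Sigma$ be a finite set of simplices of the next degree, and let $U$ belong to a countable base of neighbourhoods of $0$. Denote by $P_{\Sigma,U}$ the Banach space of chains supported on $\Sigma$, with coefficients in $M_U$ and boundary in $Y$.

By lemma \ref{away}, the space $Y$ is the union of the countably many subspaces $\partial P_{\Sigma,U}$. By Baire's theorem one of them is non-meagre. The open mapping theorem shows that the corresponding map $\partial:P_{\Sigma,U}\to Y$ is onto and open.
\end{proof}

\begin{proof}[Proof of P6]
Write $z=\sum m_\sigma\otimes\sigma$, with $G$ and $B$ as in lemma \ref{reduc}. Apply lemma \ref{mult} to the set $F$ of all vertices of simplices in the support of $z$, and put $z_n=z*u_n$. Since $r<q$, inequality \eqref{young} and lemma \ref{mult}.a give $\|z_n\|_q\to0$.

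If $\phi\in\ell^1(B)$ and $\hat\phi$ vanishes outside $V_n$, then $u_n*\phi=\phi$ by lemma \ref{mult}.b. Hence $z-z_n$ has coefficients in $M_{V_n}$.

Suppose that $k\geq1$. As $\partial z=0$, formula \eqref{bord} gives
\[
\partial z_n=\partial(z*u_n)-(\partial z)*u_n=\sum_{\sigma=(e,g_1,\dots,g_k)}\big(m_\sigma g_1*(u_n^{g_1}-u_n)\big)\otimes(e,g_1^{-1}g_2,\dots,g_1^{-1}g_k).
\]
By lemma \ref{mult}.c, these coefficients lie in $M_V$. Their $\ell^q$ norms tend to $0$, and the supports stay in a fixed finite set. Lemma \ref{baire} provides chains $w_n$ with $\partial w_n=\partial z_n$. If $k=0$, put $w_n=0$.

In both cases $z-z_n+w_n$ is a cycle with coefficients in $M$. By lemma \ref{away} it is the boundary of an $\ell^q$-chain, so it is annihilated by $c$. Therefore
\[
\langle c,z\rangle=\langle c,z_n-w_n\rangle\quad\text{for all }n .
\]
The chains $z_n-w_n$ have supports in a fixed finite set and tend to $0$ in $\ell^q$. Hence $\langle c,z\rangle=0$.
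\end{proof}

\end{document}
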